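\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb,amsthm}
\usepackage[centertags]{amsmath}

\newtheorem{teo}{Theorem}[section]
\newtheorem*{teoA1}{Theorem A.1}
\newtheorem{conj}{Conjecture}
\newtheorem{quest}{Question}
\newtheorem{cor}{Corollary}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{obs}{Remark}[section]

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Gibbs}{Gibbs}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{supp}
\newcommand{\eps}{\varepsilon}
\newcommand{\PH}{\mathcal{PH}^u}
\newcommand{\U}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
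\newcommand{\sQ}{\mathsf Q}
\newcommand{\sS}{\mathsf S}
\newcommand{\sU}{\mathsf U}

\title[Minimality and stable ergodicity with one hyperbolic bundle]{Minimal unstable foliations and stable ergodicity with only one hyperbolic bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider volume preserving diffeomorphisms with a dominated splitting $E\oplus E^u$, where $E^u$ is uniformly expanded and nothing is assumed on $E$. We prove that $C^1$-generically the unstable foliation is minimal and the volume is the only $u$-Gibbs state. We deduce that stable ergodicity and robust transitivity hold on an open and dense set of these diffeomorphisms, and that no nearby diffeomorphism, conservative or not, has a proper bi-Lyapunov stable set. In dimension 3 this proves the conjecture of Avila, Crovisier and Wilkinson that stable ergodicity is dense in the presence of a dominated splitting.
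\end{abstract}

\maketitle

\section{Introduction}

A standard way to show that an invariant set is the whole manifold is to saturate it by invariant manifolds. A Lyapunov stable set contains the unstable sets of its points, and a bi-Lyapunov stable set also contains their stable sets. When both strong foliations exist, the accessibility theorem of \cite{DW} rules out proper sets saturated by both. This is how \cite{ABD} treats strongly partially hyperbolic bi-Lyapunov stable classes (see also Corollary D of \cite{ACW3}).

For this reason Potrie \cite{Po} studies when the extremal bundles of such a class are uniform. In dimension 3 he obtains, up to reversing time, a splitting $E\oplus E^u$. There only one foliation is available, and accessibility has no meaning. The theory of stable ergodicity stops at the same point.

We show here that for volume preserving diffeomorphisms one foliation is enough.

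\subsection{Context of the problems}

Let $M$ be a closed connected manifold of dimension $d\geq 3$, let $\mu$ be a smooth volume of total mass $1$, and let $\Diff^1_\mu(M)$ be the set of $C^1$ diffeomorphisms preserving $\mu$. A property is \emph{generic} if it holds on a dense $G_\delta$ set for the $C^1$ topology.

We call $f\in \Diff^1_\mu(M)$ \emph{stably ergodic} if every $C^2$ diffeomorphism in some neighborhood of $f$ in $\Diff^1_\mu(M)$ is ergodic. We call it \emph{robustly transitive} if every diffeomorphism in such a neighborhood is transitive. Each of these properties forces a dominated splitting (\cite{BDP}, \cite{AM}), and the converse is expected to hold densely.

\begin{conj}[\cite{ACW2}]\label{conjACW}
Stable ergodicity is $C^1$-dense among the volume preserving diffeomorphisms admitting a dominated splitting.
\end{conj}

Avila, Crovisier and Wilkinson \cite{ACW2} proved this when both extremal bundles are uniformly hyperbolic, which is the $C^1$ version of the Pugh--Shub conjecture. Beyond that case there are examples and criteria (\cite{BV}, \cite{Ta}, \cite{NORH}). In dimension 3, N\'u\~nez and Rodriguez Hertz \cite{NRH} reduced the conjecture to the following problem.

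\begin{quest}\label{qmin}
Is the strong unstable foliation of a generic conservative diffeomorphism minimal?
\end{quest}

The study of minimality goes back to \cite{BDU} and \cite{PuS}. The strongest results we know, \cite{ACW4} and \cite{CP}, assume a one-dimensional center bundle. The measure theoretic counterpart asks whether there are $u$-Gibbs states other than the volume. It has been studied for smooth diffeomorphisms of 3-manifolds by measure rigidity methods (\cite{ALMS}, \cite{EPZ}).

\subsection{Definitions and statement of results}

Fix $1\leq d_u<d$. Let $\PH\subset\Diff^1(M)$ be the open set of diffeomorphisms with a dominated splitting $TM=E\oplus E^u$ such that $E^u$ has dimension $d_u$ and is uniformly expanded. Let $\PH_\mu=\PH\cap\Diff^1_\mu(M)$. The bundle $E$ may have any dimension and need not split further.

The bundle $E^u$ is tangent to the \emph{unstable foliation}. This foliation is \emph{minimal} if all its leaves are dense. An invariant probability $\nu$ is a \emph{$u$-Gibbs state} if its entropy along this foliation equals $\int\log\Jac^u\,d\nu$, where $\Jac^u=|\det Df_{/E^u}|$. For $C^2$ maps this means that the conditional measures on the leaves are absolutely continuous. We write $\Gibbs^u(f)$ for the set of these measures.

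\begin{teo}\label{teominimal}
For every $f$ in a residual subset of $\PH_\mu$, the unstable foliation is minimal and $\Gibbs^u(f)=\{\mu\}$. If $\mu$ is the volume of a symplectic form, the same holds for generic symplectomorphisms in $\PH$.
\end{teo}

In particular, Lebesgue almost every point of \emph{every} unstable leaf is equidistributed in $M$.

A compact invariant set $K$ is \emph{Lyapunov stable} if each neighborhood of $K$ contains all the forward iterates of a smaller neighborhood. It is \emph{bi-Lyapunov stable} if this holds for both $f$ and $f^{-1}$.

\begin{teo}\label{teoestable}
There is an open set $\mathcal O\subset\PH$, whose intersection with $\PH_\mu$ is dense in $\PH_\mu$, such that for every $g\in\mathcal O$:
\begin{enumerate}
\item if $g$ preserves $\mu$ and is $C^2$, then it is ergodic;
\item if $g$ preserves $\mu$, then it is transitive;
\item any two non-empty Lyapunov stable sets of $g$ intersect, and the only non-empty bi-Lyapunov stable set is $M$.
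\end{enumerate}
\end{teo}

Item (3) needs neither genericity nor preservation of volume. On $\mathcal O$ it gives a robust answer to the question studied in \cite{Po}. In dimension 3 the hypothesis on $E^u$ is automatic.

\begin{cor}\label{cordim3}
Let $d=3$, and consider the diffeomorphisms in $\Diff^1_\mu(M)$ with a dominated splitting. The stably ergodic and robustly transitive ones form an open and dense subset, and a generic one has a minimal expanding or contracting foliation. The same holds in any dimension for dominated splittings with a one-dimensional extremal bundle.
\end{cor}

We do not prove Conjecture \ref{conjACW} when neither extremal bundle is uniform, which can happen for $d\geq4$. We also do not obtain minimality for generic dissipative diffeomorphisms, since the invariance of $\mu$ is used in an essential way.

\subsection{Idea of the proof}

Compose $f$ with small random conservative kicks at scale $\rho$, drawn afresh at each iteration. The resulting Markov chain equidistributes from every starting point in a time of order $\rho^{-2}$. We want the same conclusion when the kicks are drawn once and then kept fixed.

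We use kicks at many scales and fix them from coarse to fine, one binary digit at a time, as in Lindeberg's replacement method \cite{Li}. Fixing a digit makes no difference on average, except for trajectories that meet the same kick twice. Such returns are rare, because the unstable direction spreads the noise quickly and because diffusion is transient in dimension at least 3. This alone is not enough, since the number of digits is huge. The sum of the errors is controlled by two quantities which stay small over the whole time interval: the variance of the observable and the entropy produced by the noise.

At the last scale there is no finer noise left. Its role is played by the unstable leaves, each of which crosses so many independent kicks that their effects cancel.

Besides Lindeberg's method we use Nash's heat kernel argument \cite{Na} and the concentration inequalities of Azuma and McDiarmid \cite{Mc}. Random perturbations were used in $C^1$-generic dynamics by Bochi \cite{Bo}, and to control near returns of orbits by Kaloshin and Hunt \cite{KH}. The passage from Theorem \ref{teominimal} to ergodicity is a Hopf argument in the spirit of \cite{BuDP} and \cite{Ta}.

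\subsection{Organization of the paper}

In section \ref{secteos} we deduce Theorems \ref{teominimal} and \ref{teoestable} from a perturbation result, Proposition \ref{principal}. Section \ref{secbajas} contains the proof of Corollary \ref{cordim3}. The random perturbations are introduced in section \ref{secrandom} and fixed in section \ref{secfreeze}. Proposition \ref{principal} is proved in section \ref{sechojas}. Appendix A lists the known results we use.

\section{Proof of Theorems \ref{teominimal} and \ref{teoestable}}\label{secteos}

Let $g\in\PH$ be $C^2$ and let $W$ be an unstable leaf. We denote by $\mu_W$ the measure on $W$, defined up to a constant factor, whose density $\varrho$ with respect to the leaf volume satisfies
\begin{equation}\label{densidad}
\frac{\varrho(z)}{\varrho(z')}=\prod_{t\geq1}\frac{\Jac^u(g^{-t}z')}{\Jac^u(g^{-t}z)} .
\end{equation}
Then $g_*\mu_W$ is proportional to $\mu_{g(W)}$. A \emph{weight} is a compactly supported function $\psi\colon W\to[0,1]$ which is $1$-Lipschitz for the leaf metric. We write $N_\psi$ for the $1$-neighborhood of its support in $W$.

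Given $f\in\PH$, we fix a smooth metric in which expansion and domination hold in one iterate (see \cite{Go}). We multiply it by a large constant, so that in balls of radius $10$ the leaves are graphs of small slope for all diffeomorphisms near $f$.

\begin{prop}\label{principal}
Let $f\in\PH_\mu$ be $C^\infty$ and let $\U$ be a neighborhood of $f$ in $\PH_\mu$. There is $C_0>0$ with the following property. For every $\eta>0$ and every Lipschitz function $\phi\colon M\to[-1,1]$ with $\int\phi\,d\mu=0$, there are a $C^\infty$ diffeomorphism $g\in\U$ and $n\geq1$ such that, for every unstable leaf $W$ of $g$:
\begin{itemize}
\item[(i)] the density of $\mu_W$ varies by a factor at most $C_0$ on each leaf ball of radius $3$;
\item[(ii)] for every weight $\psi$ on $W$,
\[
\Big|\int\psi\cdot\phi\circ g^n\,d\mu_W\Big|\leq\eta\,\mu_W(N_\psi).
\]
\end{itemize}
If $f$ is symplectic, $g$ can be taken symplectic.
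\end{prop}

\begin{proof}[Proof of Theorem \ref{teominimal}]
Let $V\subset M$ be open and non-empty. The set of $g\in\PH_\mu$ whose leaves all meet $V$ is open, by compactness of $M$ and continuity of the foliation. We show it is dense. By property a1) of Theorem A.1 it is enough to approximate a smooth $f$.

Take a non-zero Lipschitz function $\chi\colon M\to[0,1]$ supported in $V$, and apply Proposition \ref{principal} to $\phi=\chi-\int\chi\,d\mu$. For $x\in M$ use the weight $\psi=\max(0,1-d_W(x,\cdot))$ on the leaf $W$ of $x$. By (i), $\int\psi\,d\mu_W\geq c_0\,\mu_W(N_\psi)$ with $c_0>0$ independent of $\eta$. If $\eta<c_0\int\chi\,d\mu$, then (ii) gives $\int\psi\cdot\chi\circ g^n\,d\mu_W>0$. Thus $g^n(W)$ meets $V$, and $g^n(W)$ is an arbitrary leaf.

Now fix $\phi$ as in the proposition and $\eps>0$. By a2), the set of $g\in\PH_\mu$ such that $|\int\phi\,d\nu|<\eps$ for all $\nu\in\Gibbs^u(g)$ is open. To see that it is dense, take a Lipschitz partition of unity on $M$ whose supports have diameter less than $1$, and let $g$ be given by the proposition. Disintegrate $\nu\in\Gibbs^u(g)$ in a foliation box containing the $1$-neighborhood of each support. By a4) and (ii),
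\[
\Big|\int\phi\,d\nu\Big|=\Big|\int\phi\circ g^n\,d\nu\Big|\leq C\eta ,
\]
with $C$ independent of $\eta$.

We conclude by intersecting over a countable basis of open sets $V$, a countable family of functions $\phi$ which determines measures, and $\eps=1,\frac12,\frac13,\dots$. The symplectic case is identical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teoestable}]
Let $f\in\PH_\mu$ satisfy Theorem \ref{teominimal} and property a5). We shall find a neighborhood of $f$ in $\PH$ where (1)--(3) hold. The set $\mathcal O$ is the union of these neighborhoods.

The exponents of $f$ along $E^u$ are positive, so a5) gives a dominated splitting $E^-\oplus E^+$ and $\chi>0$ such that, almost everywhere, the exponents are below $-3\chi$ on $E^-$ and above $3\chi$ on $E^+$. This splitting persists. For $g$ near $f$ put
\[
a^-_g=\log\|Dg^N_{/E^-}\|,\quad a^+_g=\log\|Dg^{-N}_{/E^+}\|,\quad b_g^\pm=\max(0,\,a^\pm_g+2\chi N).
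\]
By dominated convergence we can fix $N$ with $\int b^\pm_f\,d\mu<\chi N/50$. Let $\cP_g$ be the set of points $x$ such that
\[
\sum_{i=0}^{n-1}a^\pm_g(g^{\mp iN}x)\leq-\chi Nn\qquad\text{for all }n\geq1\text{ and both signs.}
\]
By a6), the points of $\cP_g$ have stable and unstable discs $W^s_\eps$, $W^u_\eps$ of uniform size. Choose a finite partition of $M$ into sets of positive volume with $\mu$-null boundaries. Take them so small that $W^u_\eps(x)$ and $W^s_\eps(x')$ meet transversally whenever $x,x'\in\cP_g$ lie in the same atom.

Since $\Gibbs^u(f)=\{\mu\}$, property a2) gives a neighborhood of $f$ in which every $\nu\in\Gibbs^u(g)$ satisfies $\int b_g^\pm\,d\nu\leq\chi N/50$ and $\nu(Z)\geq\mu(Z)/2$ for all atoms $Z$. The maximal ergodic theorem for $g^{\pm N}$ gives $\nu(\cP_g)\geq 24/25$. So the atoms with $\nu(Z\cap\cP_g)=0$ have total volume at most $2/25$. Therefore:
\begin{itemize}
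\item[$(*)$] for any $\nu,\nu'\in\Gibbs^u(g)$ there is an atom $Z$ such that $Z\cap\cP_g$ has positive measure for both $\nu$ and $\nu'$.
\end{itemize}
If $g$ preserves $\mu$, then by a3) and Birkhoff's theorem the ergodic component of almost every point is a $u$-Gibbs state.

(1) Almost every ergodic component gives positive measure to $\cP_g$, so it is hyperbolic. By a7), $\mu$ has countably many ergodic components, each of positive volume. Let $\nu,\nu'$ be two of them, let $Z$ be given by $(*)$, and take a $\nu$-typical point $x\in Z\cap\cP_g$. Almost every point of $W^u_\eps(x)$ is generic for $\nu$. The stable discs of the $\nu'$-generic points of $Z\cap\cP_g$ cross $W^u_\eps(x)$, and by absolute continuity they cut it in a set of positive leaf volume. Hence $\nu=\nu'$.

(2) Let $V,V'$ be non-empty open sets, take typical points $x\in V$ and $x'\in V'$, and apply $(*)$ to their ergodic components. There are arbitrarily large $n,n'$ with $g^nx$ and $g^{-n'}x'$ in $Z\cap\cP_g$. For large such times, $W^u_\eps(g^nx)\subset g^n(V)$ and $W^s_\eps(g^{-n'}x')\subset g^{-n'}(V')$. These two discs intersect, so $g^{n+n'}(V)$ meets $V'$.

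(3) A non-empty Lyapunov stable set $K$ contains the unstable sets of its points. In particular it contains a leaf, so by a3) it carries a $u$-Gibbs state. Let $K'$ be any compact invariant set carrying a $u$-Gibbs state. By $(*)$ there are $x\in K$ and $x'\in K'$ such that $W^u_\eps(x)\subset K$ meets $W^s_\eps(x')$. The $\omega$-limit set of the intersection point lies in $K\cap K'$. This proves the first assertion.

By a3) we may also take $K'=\omega(y)$ for Lebesgue almost every $y$. If $K$ is Lyapunov stable for $g^{-1}$ as well, then $\omega(y)\cap K\neq\emptyset$ implies $y\in K$. So $K$ is dense, and $K=M$.
\end{proof}

\section{Low dimensional consequences}\label{secbajas}

\begin{proof}[Proof of Corollary \ref{cordim3}]
Replacing $f$ by $f^{-1}$ if necessary, we have a dominated splitting $E\oplus F$ with $\dim F=1$. Domination gives $C>0$ and $\theta<1$ with
\[
|\det Df^n_{/E}|\leq\big(C\theta^n\|Df^n_{/F}\|\big)^{d-1}.
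\]
As $f$ preserves volume, $|\det Df^n_{/E}|\cdot\|Df^n_{/F}\|$ is bounded away from zero. Hence $\|Df^n_{/F}\|$ grows at a uniform exponential rate, and $f\in\PH_\mu$ with $d_u=1$. Theorems \ref{teominimal} and \ref{teoestable} now apply. In dimension 3 every dominated splitting has a one-dimensional extremal bundle.
\end{proof}

\begin{obs}
In dimension 3, the main result of \cite{NRH} then shows that a generic conservative diffeomorphism with a dominated splitting is even stably Bernoulli.
\end{obs}

\section{Random perturbations}\label{secrandom}

From now on $f$, $\U$ and $\phi$ are as in Proposition \ref{principal}. The letters $C$ and $\kappa$ denote large and small positive constants which may change from line to line. They do not depend on the integers $k$ and $J$ introduced below, nor on $\eta$. Densities and $L^p$ norms refer to $\mu$.

After shrinking $\U$, there are a cone field $\mathcal C$ around $E^u$ and $1<\lambda<\Lambda$ such that every $g\in\U$ has the following properties.
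\begin{itemize}
\item[-] $g^{\pm1}$ are $\Lambda$-Lipschitz, and $Dg$ acts as a uniform contraction on the $d_u$-planes contained in $\mathcal C$.
\item[-] If $d(x,y)\leq10$ and the chord from $x$ to $y$ lies in $\mathcal C$, then so does the chord from $gx$ to $gy$, and $d(gx,gy)\geq\lambda\,d(x,y)$.
\item[-] The chords of leaf balls of radius $3$ lie in $\mathcal C$.
\end{itemize}

\subsection{The kicks}

Fix a finite atlas in which $\mu$ is the Lebesgue measure, with Darboux charts in the symplectic case. For $j\geq j_0$ put
\[
\rho_j=2^{-j},\qquad r_j=j^{-3}\rho_j,
\]
and choose a maximal $\rho_j$-separated set $\{x_c\}$ in $M$. Its indices $c$ are the \emph{cells of level $j$}. We write $K_c=B(x_c,4\rho_j)$ and $B_c=B(x_c,5\rho_j)$. At each level these balls have bounded overlap.

For each cell choose a chart containing $B_c$, and smooth divergence free (or Hamiltonian) vector fields $X_{c,1},\dots,X_{c,d}$ supported in $K_c$. We require that they equal the coordinate fields on $B(x_c,3\rho_j)$ and that their derivatives of order $i\leq2$ are bounded by $C\rho_j^{-i}$. Such fields are obtained by cutting off a linear potential.

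For $t_c\in[-1,1]^d$, the \emph{kick} $h_c$ is the composition of the time $r_jt_{c,i}$ maps of the fields $X_{c,i}$. Let $H_j$ be the composition of all the kicks of level $j$, in a fixed order. Given a last level $J$, let $\cG$ be the family of the maps
\[
g=f\circ H_{j_0}\circ H_{j_0+1}\circ\dots\circ H_J ,
\]
for all values of the parameters. The finest kicks act first.

Each point is moved by a bounded number of kicks of each level. So $H_j$ is $Cj^{-3}$-close to the identity in the $C^1$ topology, and $DH_j$ is $Cj^{-3}2^j$-Lipschitz. We fix $j_0$ large, independently of $J$, so that the following holds.

\begin{itemize}
\item[(k1)] $\cG\subset\U$, and the derivative of each $g\in\cG$ has modulus of continuity $C\omega$, where
\[
\omega(\tau)=\tau+\sum_{j=j_0}^Jj^{-3}\min(1,2^j\tau).
\]
\item[(k2)] The kicks of levels $\geq j$ together move points by at most $\rho_j/10$. In particular $g(x)$ depends on $t_c$ only if $x\in B_c$.
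\item[(k3)] Let $c$ have level $j$ and write $g=\beta\circ h_c\circ\alpha$, where $\alpha$ collects the kicks acting before $h_c$. If $d(x,x_c)\leq\frac32\rho_j$, then $g(x)=\beta(\alpha(x)+r_jt_c)$ in the chart of $c$.
\end{itemize}

The parameters $t_c$ will be independent and uniformly distributed.

\subsection{The Markov chains}

Write $t_{c,i}=\sum_{l\geq1}2^{-l}a_{c,i,l}$, where the \emph{digits} $a_{c,i,l}=\pm1$ are independent fair signs. A \emph{scheme} consists in giving fixed values to some digits, which we call \emph{frozen}, and drawing all the others afresh at each iteration. It defines a Markov chain on $M$ with operator $Pv(x)=\E\,v(g(x))$. Both $P$ and its adjoint $P^*$ are averages of compositions with maps preserving $\mu$.

\begin{lema}\label{calor}
Consider a scheme in which no digit of level $i$ is frozen, and put $r=r_i$. For all $x,y\in M$, $n\geq1$ and $s>0$:
\begin{enumerate}
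\item $P(x,\cdot)$ has density at most $Cr^{-d}$, and $\Lip(Pv)\leq Cr^{-1}\|v\|_\infty$;
\item $P^n(x,\cdot)$ has density at most $C(r^2n)^{-d/2}+C$, and if $\int v\,d\mu=0$ then $\|P^nv\|_2\leq(1-\kappa r^2)^n\|v\|_2$;
\item $P^n(x,B(y,s))\leq C\,\dfrac sr\,(e^{-\kappa n}+r^\kappa)$.
\end{enumerate}
\end{lema}

\begin{proof}
(1) Choose a cell $c$ of level $i$ with $d(x,x_c)\leq\rho_i$, and condition on all parameters except $t_c$. By (k3), the law of $g(x)$ is the image under $\beta$ of the uniform law on a cube of side $2r$ centered at $\alpha(x)$. This bounds the density. Replacing $x$ by a nearby point $x'$ translates the cube by at most $Cd(x,x')$, which gives the Lipschitz bound.

(2) The quantity $\|v\|_2^2-\|Pv\|_2^2$ is the integral over $x$ of the variance of $v(g(x))$. Conditioning on all parameters except one does not increase the mean variance, and the cells have bounded overlap. So this quantity is at least
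\[
\kappa\,\E\sum_c\int_{B(x_c,\frac32\rho_i)}\big|v(\beta(\alpha x+rt_c))-v(\beta(\alpha x+rt_c'))\big|^2\,d\mu(x),
\]
where $t'_c$ is an independent copy of $t_c$.

The pair $(\alpha x+rt_c,\alpha x+rt'_c)$ has density at least $\kappa r^{-d}$ on the set of pairs $(z,z')$ with $d(z,x_c)\leq1.3\rho_i$ and $d(z,z')\leq\kappa r$. The maps $\beta=\beta_c$ preserve $\mu$ and are uniformly bi-Lipschitz, and by (k2) the sets $\beta_c(B(x_c,1.3\rho_i))$ cover $M$. Hence
\[
\|v\|_2^2-\|Pv\|_2^2\geq\kappa\,\mathcal D(v),\qquad
\mathcal D(v)=r^{-d}\iint_{d(z,z')\leq\kappa r}|v(z)-v(z')|^2 .
\]
The same argument with the inverse maps, after conditioning on the levels below $i$, gives this inequality for $P^*$.

Averaging $v$ at scale $r$ with a partition of unity gives a function $w$ with $\|v-w\|_2^2+r^2\|\nabla w\|_2^2\leq C\mathcal D(v)$ and $\|w\|_1\leq C\|v\|_1$. The Poincar\'e inequality on $M$ yields $\|v\|_2^2\leq Cr^{-2}\mathcal D(v)$ for $v$ of zero mean, which proves the second assertion. On balls of radius $s\in[r,1]$ it yields
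\[
\|v\|_2^2\leq C(s/r)^2\,\mathcal D(v)+Cs^{-d}\|v\|_1^2 .
\]

Now let $\|v\|_1=1$ and $e_n=\|P^nv\|_2^2$. By (1), $e_1\leq Cr^{-d}$. As long as $e_n$ exceeds a large constant, we take $s$ to be a large multiple of $e_n^{-1/d}$ and get $e_n-e_{n+1}\geq\kappa r^2e_n^{1+2/d}$. So $e_n\leq C(r^2n)^{-d/2}+C$. The same bound holds for $P^*$. Writing $P^n$ as a product of two halves, from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$, we get the bound on the density.

(3) Suppose first that $n\leq n_1=\lfloor\kappa\log(1/r)\rfloor$, with $\kappa$ so small that $Cr\Lambda^{n_1}\leq10$. Condition on all parameters at all times, except on $t_c$ at the first step, where $c$ is as in (1). Slice the cube by parallel segments in a direction of $E^u(x_c)$. The chords of each segment stay in $\mathcal C$ and are expanded during the $n$ steps. So the points of a segment which land in $B(y,s)$ form a set of diameter at most $Cs\lambda^{-n}$, and the probability is at most $C(s/r)\lambda^{-n}$. For $n>n_1$, apply this to the last $n_1$ steps.
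\end{proof}

\subsection{Short returns}

The kicks also make short near-periodic orbits rare.

\begin{lema}\label{retornos}
Let $G=f\circ H_{j_0}\circ\dots\circ H_j$, with parameters drawn once, and let $x$ be an independent point with law $\mu$. For $n\geq1$ and $s\geq\rho_j$,
\[
\PP\big(d(G^nx,x)\leq s\big)\leq(nj)^{Cn}s^d .
\]
\end{lema}

\begin{proof}
Let $Z_n$ be the least constant such that this probability is at most $Z_ns^d$ for all $s\geq\rho_j$ and all times up to $n$, with $Z_0=0$. Put $x_t=G^tx$ and $\sigma=\min_{t<n-1}d(x_t,x_{n-1})$. Since $G$ preserves $\mu$,
\[
\PP(\sigma\leq s')\leq nZ_{n-1}s'^{\,d}\qquad\text{for }s'\geq\rho_j .
\]
In particular the event $\sigma\leq6\rho_j$ has probability at most $CnZ_{n-1}s^d$.

Outside this event, let $i\leq j$ be the first level with $\sigma>6\rho_i$. For some cell $c$ of level $i$ the following event $E_c$ occurs: $d(x_{n-1},x_c)\leq\rho_i$, no earlier point $x_t$ lies in $B_c$, and $\sigma\leq12\rho_i$ if $i>j_0$.

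By (k2), $E_c$ does not depend on $t_c$. By (k3), given $E_c$ and all the other variables, $x_n$ falls in $B(x,s)$ with probability at most $C(s/r_i)^d$. The sum of $\PP(E_c)$ over the cells of level $i$ is at most $C$ if $i=j_0$, and at most $CnZ_{n-1}\rho_i^d$ if $i>j_0$. Summing over $i$ gives $Z_n\leq C+Cnj^{3d+1}Z_{n-1}$, and the lemma follows.
\end{proof}

\section{Freezing the noise}\label{secfreeze}

Let $k$ be a large integer, and put
\[
J=40k,\qquad T=\lceil2^{5k/2}\rceil,\qquad\delta=k^{-10}.
\]
For $k\leq j\leq J$, let $P_j$ be the scheme in which exactly the levels below $j$ are frozen. The aim of this section is the following statement.

\begin{prop}\label{congelar}
If $k$ is large, the parameters of the levels below $J$ can be chosen so that $\|P_J^n\phi\|_\infty\leq1/k$ for some $n\leq2T$.
\end{prop}

\subsection{Visits to a cell}

Fix $k\leq j<J$ and the parameters of the levels below $j$. Let $G=f\circ H_{j_0}\circ\dots\circ H_{j-1}$. An \emph{intermediate} scheme is one obtained from $P_j$ by freezing some digits of level $j$.

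Lemma \ref{calor} applies to every intermediate scheme with $r=r_{j+1}\geq\kappa k^{-3}\rho_j$. So for each cell $c$ of level $j$ and each $y\in M$,
\[
P^t(y,B_c)\leq k^C\min\big(e^{-\kappa t}+2^{-\kappa k},\ t^{-d/2}+\rho_j^d\big).
\]
Since $d\geq3$, the series $\sum t^{-d/2}$ converges and $T\rho_j^d\leq2\cdot2^{-k/2}$. We use the first bound for $t\leq2^{\kappa k/2}$ and the second for larger $t$. For $n_0=\lceil C_1\log k\rceil$, with $C_1$ a large constant, this gives
\begin{equation}\label{visitas}
\sum_{t=n_0}^{2T}P^t(y,B_c)\leq\delta,\qquad\qquad
\sum_{t=2^k}^{2T}P^t(y,B_c)\leq k^C2^{-k/2}.
\end{equation}

During $n_0+1$ steps, a trajectory of an intermediate scheme stays within $C\Lambda^{n_0}\rho_j$ of the $G$-orbit of its starting point. Let $s_j=k^{C_2}\rho_j$, with $C_2$ so large that $s_j$ is much bigger than this distance. A cell $c$ of level $j$ is called
\begin{itemize}
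\item[-] \emph{recurrent}, if $d(G^tx_c,x_c)\leq s_j$ for some $1\leq t\leq n_0+1$;
\item[-] \emph{early for $x$}, if $d(G^tx,x_c)\leq s_j$ for some $0\leq t\leq n_0+1$.
\end{itemize}
At most $k^C$ cells are early for a given $x$. By \eqref{visitas}, every intermediate scheme has the following two properties.
\begin{itemize}
\item[(v1)] If $c$ is not early for $x$, then $x\notin B_c$, and the chain started at $x$ visits $B_c$ at most $\delta$ times on average up to time $2T$.
\item[(v2)] If $c$ is not recurrent, a trajectory which is in $K_c$ while the kick $h_c$ acts comes back to $B_c$ within the next $2T$ steps with conditional probability at most $\delta$.
\end{itemize}

\subsection{Freezing one level}

\begin{lema}\label{unnivel}
Assume that at most $\exp(\log^3k)$ cells of level $j$ are recurrent, and that $n+2^k+1\leq2T$. With probability at least $1-e^{-k^2}$ over the parameters of level $j$,
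\[
\|P_{j+1}^{\,n+2^k+1}\phi\|_\infty\leq\|P_j^n\phi\|_\infty+Ck^{-3}.
\]
\end{lema}

\begin{proof}
Put $m=n+2^k$. We fix $x\in M$ and show that the bound holds at $x$ with probability at least $1-2e^{-\kappa k^3}$. This is enough: by Lemma \ref{calor}(1) the function $P_{j+1}^{m+1}\phi$ is $2^{41k}$-Lipschitz, so we only need to check it on a $2^{-50k}$-dense set, which has at most $e^{Ck}$ points.

We pass from $P_j$ to $P_{j+1}$ in three steps, using repeatedly the identity
\begin{equation}\label{telescopica}
P'^{\,n}-P^n=\sum_{t=0}^{n-1}P'^{\,t}(P'-P)P^{n-1-t},
\end{equation}
and the same identity with $P$ and $P'$ exchanged.

\medskip
\emph{Step 1: the small digits.}
Freeze the digits $a_{c,i,l}$ of level $j$ with $l>100k$. This changes each map by at most $C2^{-100k}$ in the uniform norm. The functions $P^t\phi$ are $2^{41k}$-Lipschitz. By \eqref{telescopica}, $P^n\phi$ changes by less than $k^{-3}$ at every point.

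\medskip
\emph{Step 2: the exceptional cells.}
Let $\cS$ be the set of cells of level $j$ which are recurrent or early for $x$. Freeze all their digits, passing from the current scheme $P$ to $P'$. For $|v|\leq1$, the function $(P'-P)v$ is bounded by $2$ and vanishes outside $\bigcup_{c\in\cS}B_c$. Applying $P'^{\,2^k}$ to \eqref{telescopica} and using \eqref{visitas}, we get
\[
\|P'^{\,m}\phi\|_\infty\leq\|P^n\phi\|_\infty+2\,\#\cS\cdot k^C2^{-k/2}\leq\|P^n\phi\|_\infty+k^{-3}.
\]
Steps 1 and 2 are valid for all values of the digits involved.

\medskip
\emph{Step 3: the remaining digits.}
At most $e^{Ck}$ digits of level $j$ remain. We freeze them one at a time and follow the number
\[
F=P^{m+1}\phi(x)=\langle\nu_0,P^m\phi\rangle ,
\]
where $P$ is the current scheme and $\nu_0$ is the density of $P(x,\cdot)$. By (v1), $\nu_0$ does not depend on the remaining digits. By Lemma \ref{calor}(1), $\log\|\nu_0\|_\infty\leq Ck$.

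Let $e$ be a remaining digit, belonging to the cell $c$. It contributes to $g$ a factor $h^{\pm1}$, where $h$ preserves $\mu$ and is supported in $K_c$. Let $\sU_\pm v=v\circ h^{\pm1}$, and put
\[
\sS=\tfrac12(\sU_++\sU_-),\qquad\sD=\tfrac12(\sU_+-\sU_-).
\]
Then $P=\sA\sS\sB$, where $\sA$ and $\sB$ average over the factors of $g$ acting before and after this one. Freezing $e$ at the value $a=\pm1$ gives $P'=P+a\,\sA\sD\sB$. For $0\leq t<m$ define
\[
p_t=\sA^*P^{*t}\nu_0,\quad\bar p_t=\sS^*p_t,\quad q_t=\sD^*p_t,\quad\zeta_t=\sD\sB P^{m-1-t}\phi .
\]
Thus $p_t$ and $\bar p_t$ are the densities of the chain just before and just after this factor acts at step $t$. The functions $q_t$ and $\zeta_t$ vanish outside $K_c$. We attach to the digit $e$ a variance and an entropy:
\[
V_e=\sum_t\int p_t\zeta_t^2,\qquad I_e=\sum_t\big(\Ent p_t-\Ent\bar p_t\big),\qquad\text{where }\Ent p=\int p\log p .
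\]

Summing over the remaining digits, we claim that
\begin{equation}\label{presupuesto}
\sum_eV_e\leq1,\qquad\qquad\sum_eI_e\leq Ck .
\end{equation}
Indeed, run the chain from $\nu_0$, revealing the factors of $g$ one after the other. The conditional expectations of the final value of $\phi$ form a martingale bounded by $1$. Its increment at the digit $e$ and the step $t$ is $\pm\zeta_t$, evaluated at the current position. Orthogonality of the increments gives the first bound. For the second, averaging over any factor does not increase $\Ent$, by convexity. So the sum is at most the total decrease of $\Ent$, which is at most $\Ent\nu_0\leq Ck$ because $\Ent\geq0$.

The densities $\bar p_t\pm q_t$ are the images of $p_t$ under $h^{\pm1}$, so they have the same entropy as $p_t$. Since $(1+y)\log(1+y)+(1-y)\log(1-y)\geq y^2$ on $[-1,1]$,
\begin{equation}\label{entropia}
\sum_t\int\frac{q_t^2}{\bar p_t}\leq2I_e .
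\end{equation}

Using \eqref{telescopica} twice, the change in $F$ is
\begin{equation}\label{incremento}
F'-F=a\sum_t\langle p_t,\zeta_t\rangle+\sum_t\langle q_t,w_t\rangle,\qquad
w_t=\sum_{t'>t}\sB P'^{\,t'-t-1}\sA\zeta_{t'} .
\end{equation}
By (v1) and the Cauchy--Schwarz inequality,
\begin{equation}\label{primerorden}
\Big|\sum_t\langle p_t,\zeta_t\rangle\Big|\leq\sqrt{\delta V_e}.
\end{equation}

To bound the second sum, we regard $p,\bar p,\zeta,w$ as functions on $\{0,\dots,m-1\}\times K_c$. Let $\sQ$ be the first return operator. That is, start the chain at $y\in K_c$ just after our factor acts at step $t$, and let $(t',y')$ be the next step and position at which it arrives at this factor inside $K_c$. Then $\sQ v(t,y)$ is the expectation of $v(t',y')$, counting $0$ if there is no such step before $m$.

The operator $\sQ$ is positive and does not depend on $a$, and $\sQ1\leq\delta$ by (v2). Decomposing the trajectories of $P'$ according to their successive returns gives
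\[
w=\sum_{i\geq0}\sQ(\sU_a\sQ)^i\zeta .
\]
Decomposing the trajectories of $P$ according to their previous passage gives $\sQ^*\bar p\leq p$. We also have $\sS^*p=\bar p$, and $\sU_a\leq2\sS$ as positive operators. By Cauchy--Schwarz,
\[
\big(\sQ(\sU_a\sQ)^i\zeta\big)^2\leq\delta^{i+1}\,\sQ(\sU_a\sQ)^i(\zeta^2)\leq\delta^{i+1}2^i\,\sQ(\sS\sQ)^i(\zeta^2).
\]
The integral of the right hand side against $\bar p$ is at most $\delta^{i+1}2^iV_e$. Summing the square roots over $i$ gives $\|w\|_{L^2(\bar p)}\leq2\sqrt{\delta V_e}$. Together with \eqref{entropia},
\begin{equation}\label{segundoorden}
\Big|\sum_t\langle q_t,w_t\rangle\Big|\leq3\sqrt{\delta\,I_eV_e}.
\end{equation}

We now choose the order. When $b$ digits remain, \eqref{presupuesto} provides one of them with $V_e\leq2/b$ and $I_e\leq Ck/b$, and we freeze that one. The choice depends only on the digits already frozen, so the value $a$ is still a fair sign independent of the past.

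By \eqref{segundoorden}, the second terms in \eqref{incremento} add up to at most
\[
C\sqrt{\delta k}\sum_{b\leq e^{Ck}}\frac1b\leq Ck^{-7/2}.
\]
The first terms are martingale increments. By \eqref{primerorden} they are bounded by $\sqrt{2\delta/b}$, and the squares of these bounds add up to at most $Ck^{-9}$. By Azuma's inequality, their sum exceeds $k^{-3}$ in absolute value with probability at most $2e^{-\kappa k^3}$. At the end of the process the scheme is $P_{j+1}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{congelar}]
Draw the parameters of all levels below $J$ at random. If $c$ is a recurrent cell of level $j$, every point of $B(x_c,\rho_j/2)$ returns within distance $2s_j$ of itself in at most $n_0+1$ iterates of $G$. These balls are disjoint. By Lemma \ref{retornos}, the expected number of recurrent cells of level $j$ is at most $\exp(C\log^2k)$. By Markov's inequality, the hypothesis of Lemma \ref{unnivel} holds for all $k\leq j<J$ with probability tending to $1$ as $k\to\infty$.

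By Lemma \ref{calor}(1) and (2),
\[
\|P_k^T\phi\|_\infty\leq Cr_k^{-d/2}(1-\kappa r_k^2)^{T-1}\leq k^{-3},
\]
since $r_k^2T\geq k^{-6}2^{k/2}$. Apply Lemma \ref{unnivel} to the levels $k,\dots,J-1$ in turn. With probability tending to $1$ we get $\|P_J^n\phi\|_\infty\leq Ck^{-2}$ for $n=T+39k(2^k+1)\leq2T$.
\end{proof}

\section{Proof of Proposition \ref{principal}}\label{sechojas}

\subsection{Unstable plaques}

Let $g\in\cG$, and let $z,z'$ lie in the same leaf at distance $\tau\leq6$. Their backward iterates are at distance at most $\lambda^{-t}\tau$. By (k1) and the contraction of planes in $\mathcal C$, the planes $E^u(z)$ and $E^u(z')$ differ by at most $C\omega(\tau)$. The same then holds for $\log\Jac^u$. Since
\[
\sum_{t\geq0}\omega(6\lambda^{-t})\leq C+C\sum_jj^{-2}<\infty ,
\]
formula \eqref{densidad} gives item (i) of the proposition for every $g\in\cG$, with $C_0$ independent of $J$. We shall also use that $\omega(\tau)\leq C2^J\tau$.

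Put $\ell=2^{-20k}$, so that $\rho_J=\ell^2$. Take a partition of unity $\{\chi_i\}$ by $C/\ell$-Lipschitz functions supported in balls $B(y_i,2\ell)$ with bounded overlap. Near $y_i$ we use exponential coordinates, with axes given by the splitting $E^u\oplus E$ of $f$ at $y_i$.

Fix a large constant $L$, and let $V_i$ be the ball of radius $L\ell$ in the axis $E$. For $y\in V_i$, the \emph{plaque} $\Delta_i(g,y)$ is the piece of the leaf of $g$ through $y$ which is a graph over the ball of radius $L\ell$ in the axis $E^u$. For fixed $i$ and $g$, these plaques are pairwise disjoint, cover $\supp\chi_i$, and lie in $B(y_i,3L\ell)$. Let $\sigma_i(g,y)$ be the normalized restriction of $\mu_W$ to $\Delta_i(g,y)$.

The next lemma says that this measure is determined, to high precision, by the recent past.

\begin{lema}\label{placas}
There are constants $C_3,C_4$ such that the following holds for $N=C_3k$. Let $g,\hat g\in\cG$ coincide on $B(g^{-t}y,10L\ell)$ for $1\leq t\leq N$, and let $y,\hat y\in V_i$ satisfy $d(y,\hat y)\leq e^{-C_4N}$. Then for every function $v$ with $|v|\leq2$ and $\Lip(v)\leq2^{42k}$,
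\[
\Big|\int v\,d\sigma_i(g,y)-\int v\,d\sigma_i(\hat g,\hat y)\Big|\leq T^{-3}.
\]
\end{lema}

\begin{proof}
Fix $C_4$ large in terms of $\Lambda$. The backward orbits of $y$ and $\hat y$ then stay $e^{-N}$-close for $N$ steps, and the backward iterates of both plaques remain in the balls where $g=\hat g$. The derivative of $g$ is $C2^J$-Lipschitz. So, in charts centered on these two orbits, the two sequences of maps are $C2^Je^{-N}$-close in the $C^1$ topology. The graph transform is a uniform contraction for the distance $\sup|\gamma(s)-\hat\gamma(s)|/|s|$ between graphs through the origin (see \cite{HPS}). Hence points $z,\hat z$ of the two plaques over the same base point satisfy $d(z,\hat z)\leq C2^Je^{-\kappa N}$.

Take $\kappa'>0$ small in terms of $\kappa$ and $\Lambda$. For $t\leq2\kappa'N$ the points $g^{-t}z$ and $\hat g^{-t}\hat z$ are $C2^Je^{-\kappa N/2}$-close. By the contraction of planes in $\mathcal C$, for $0\leq t\leq\kappa'N$ the unstable planes of $g$ and $\hat g$ at these points differ by at most $C4^Je^{-\kappa''N}$, for some $\kappa''>0$.

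Thus the volume elements of the two graphs, and the factors of \eqref{densidad} with $t\leq\kappa'N$, agree up to a relative error $C4^Je^{-\kappa''N}$ each. For each of the two maps, the product of the remaining factors is $1+O(2^J\lambda^{-\kappa'N})$. Since $J=40k$, all these errors add up to less than $2^{-100k}$ if $C_3$ is large. The lemma follows.
\end{proof}

\subsection{The last level}

Fix the levels below $J$ and the time $n\leq2T$ given by Proposition \ref{congelar}. Put $v_t=P_J^{n-t}\phi$ for $0\leq t\leq n$. Now draw the parameters of level $J$ once, obtaining $g\in\cG$, and define
\[
\xi_t=v_{t+1}\circ g-v_t\qquad(0\leq t<n).
\]
Then
\begin{equation}\label{suma}
\phi\circ g^n=v_0+\sum_{t=0}^{n-1}\xi_t\circ g^t,\qquad\|v_0\|_\infty\leq1/k .
\end{equation}
We have $|\xi_t|\leq2$, and $\Lip(\chi_i\xi_t)\leq2^{42k}$ by Lemma \ref{calor}(1). For each fixed $x$, the variable $\xi_t(x)$ has zero mean, because $v_t=P_Jv_{t+1}$. It depends only on the cells $c$ of level $J$ with $x\in B_c$.

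\begin{lema}\label{cancelacion}
If $k$ is large, the parameters of level $J$ can be chosen so that, for every $t<n$, every leaf $W$ of $g$ and every weight $\psi$ on $W$,
\[
\Big|\int\psi\,\xi_t\,d\mu_W\Big|\leq T^{-2}\mu_W(N_\psi).
\]
\end{lema}

\begin{proof}
Let $\hat g_i$ be the map obtained from $g$ by setting $t_c=0$ for the cells of level $J$ such that $B_c$ meets $B(y_i,2\ell)$. It coincides with $g$ outside $B(y_i,3\ell)$. It is independent of the parameters of these cells, and these parameters determine the function $\chi_i\xi_t$.

Fix $i$, $t$ and $\hat y\in V_i$, condition on $\hat g_i$, and write $\hat\sigma=\sigma_i(\hat g_i,\hat y)$. The variable $\int\chi_i\xi_t\,d\hat\sigma$ has zero mean. Changing one parameter $t_c$ changes it by at most $2\hat\sigma(B_c)$. By bounded distortion $\hat\sigma(B_c)\leq C\rho_J/\ell=C\ell$, so $\sum_c\hat\sigma(B_c)^2\leq C\ell$. McDiarmid's inequality gives
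\[
\PP\Big(\Big|\int\chi_i\xi_t\,d\hat\sigma\Big|>T^{-3}\Big)\leq2\exp\big(-\kappa T^{-6}\ell^{-1}\big)\leq2\exp(-\kappa2^{5k}).
\]
Let $\hat y$ run over an $e^{-C_4N}$-dense subset of $V_i$. There are at most $e^{Ck}$ triples $(i,t,\hat y)$, so we can choose the parameters of level $J$ so that none of these events occurs.

Call the plaque $\Delta_i(g,y)$ \emph{free} if $g^{-s}y\notin B(y_i,20L\ell)$ for $1\leq s\leq N$. For a free plaque, Lemma \ref{placas} applies with $\hat g=\hat g_i$ and gives
\begin{equation}\label{libre}
\Big|\int\chi_i\xi_t\,d\sigma_i(g,y)\Big|\leq2T^{-3}.
\end{equation}

We show that the other plaques carry little mass. Every point $z$ of such a plaque satisfies $d(g^{-s}z,z)\leq C\ell$ for some $1\leq s\leq N$. Suppose that two points $z,z'$ of a leaf ball of radius $1/2$ satisfy this for the same $s$. Then
\[
d(z,z')\leq2C\ell+d(g^{-s}z,g^{-s}z')\leq2C\ell+\lambda^{-1}d(z,z'),
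\]
so $d(z,z')\leq C'\ell$. By bounded distortion, the points lying in non-free plaques fill at most a proportion $CN\ell$ of the $\mu_W$-measure of each such ball.

Finally, write $\psi\xi_t=\sum_i\psi\chi_i\xi_t$ and split the integral over the plaques contained in $W$ which meet $\supp\psi$. These plaques have bounded overlap and lie in $N_\psi$. On each of them $\psi$ is constant up to $C\ell$. Use \eqref{libre} on the free plaques. For the others, use the previous paragraph together with a cover of $\supp\psi$ by leaf balls of radius $1/2$ with bounded overlap. We get
\[
\Big|\int\psi\,\xi_t\,d\mu_W\Big|\leq C\big(T^{-3}+N\ell\big)\,\mu_W(N_\psi)\leq T^{-2}\mu_W(N_\psi).\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{principal}]
Let $\psi$ be a weight on a leaf $W$. Since $g^{-1}$ contracts the leaves, $\psi_t=\psi\circ g^{-t}$ is a weight on $g^t(W)$ and $N_{\psi_t}\subset g^t(N_\psi)$. Normalize $\mu_{g^t(W)}=g^t_*\mu_W$. Lemma \ref{cancelacion} gives
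\[
\Big|\int\psi\cdot\xi_t\circ g^t\,d\mu_W\Big|=\Big|\int\psi_t\,\xi_t\,d\mu_{g^t(W)}\Big|\leq T^{-2}\mu_W(N_\psi).
\]
By \eqref{suma},
\[
\Big|\int\psi\cdot\phi\circ g^n\,d\mu_W\Big|\leq\Big(\frac1k+\frac2T\Big)\mu_W(N_\psi),
\]
which is (ii) when $k$ is large. The map $g$ is a composition of $f$ with finitely many kicks, so it is $C^\infty$. It belongs to $\U$ by (k1), and it is symplectic in the symplectic case.
\end{proof}

\section*{Appendix A. Some known properties}

We collect the results quoted in section \ref{secteos}.

\begin{teoA1}\leavevmode
\begin{itemize}
\item[a1)] $C^\infty$ diffeomorphisms are dense in $\Diff^1_\mu(M)$ \cite{Av} and among $C^1$ symplectomorphisms \cite{Ze}.

\item[a2)] For $g\in\PH$, the set $\Gibbs^u(g)$ is non-empty, compact and convex. If $g_n\to g$ in the $C^1$ topology and $\nu_n\in\Gibbs^u(g_n)$ converges to $\nu$, then $\nu\in\Gibbs^u(g)$ (\cite{Ya}, \cite{HYY}).

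\item[a3)] Let $g\in\PH$. For Lebesgue almost every $x\in M$, and for Lebesgue almost every $x$ in any given unstable leaf, all accumulation points of $\frac1n\sum_{t<n}\delta_{g^tx}$ belong to $\Gibbs^u(g)$ (\cite{CYZ}, \cite{HYY}).

\item[a4)] If $g\in\PH$ is $C^2$ and $\nu\in\Gibbs^u(g)$, the conditional measures of $\nu$ on the plaques of a foliation box are proportional to the measures $\mu_W$ defined by \eqref{densidad} (\cite{Le}; see also \cite{PS}, \cite{HYY}).

\item[a5)] For generic $f\in\Diff^1_\mu(M)$, either all Lyapunov exponents vanish almost everywhere, or $f$ is ergodic and has a dominated splitting $TM=E^-\oplus E^+$ whose exponents are almost everywhere negative on $E^-$ and positive on $E^+$ (\cite{ACW1}, Theorem B).

\item[a6)] Let $f$ have a dominated splitting $E^-\oplus E^+$, and fix $N\geq1$ and $\chi>0$. There are $\eps>0$ and a $C^1$ neighborhood of $f$ such that the following holds for every $g$ in it. If
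\[
\prod_{i=0}^{n-1}\|Dg^N_{/E^-(g^{iN}x)}\|\leq e^{-\chi Nn}\qquad\text{for all }n\geq1,
\]
then $x$ is the center of a $C^1$ disc $W^s_\eps(x)$ of radius $\eps$ and dimension $\dim E^-$, tangent to a narrow cone around $E^-$, whose forward iterates shrink at a uniform exponential rate. The symmetric statement holds for $E^+$ (\cite{HPS}; \cite{ABC}, section 8).

\item[a7)] If $g$ is $C^2$, preserves $\mu$ and has no zero exponent almost everywhere, then $\mu$ has countably many ergodic components, each of positive volume. The stable and unstable laminations are absolutely continuous \cite{Pe}.
\end{itemize}\end{teoA1}

\end{document}
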